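\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\IH{{\mathbb H}}
\def\IP{{\mathbb P}}
\def\IR{{\mathbb R}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cG{{\cal G}}
\def\cI{{\cal I}}
\def\cJ{{\cal J}}
\def\cL{{\cal L}}
\def\cN{{\cal N}}
\def\cT{{\cal T}}
\def\ve{\varepsilon}
\def\wt{\widetilde}

\begin{document}

\begin{center}
{\bf ON THE FILLING AND FRAGMENTATION OF LARGE HYPERBOLIC SURFACES BY BROWNIAN MOTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We run Brownian motion on a closed hyperbolic surface of large genus and ask when its path fills the surface, that is, meets every non-contractible loop. For surfaces with a uniform spectral gap and few short geodesics we prove that a sharp transition takes place at time $\frac{\pi}{3}$ times the area. Before this time the complement of the path has a component of macroscopic area which contains a non-contractible loop. After it all components have negligible area, and only closed geodesics of bounded length can still prevent filling. For Weil--Petersson random surfaces we deduce that the filling time divided by the area converges in law, and that the support of the limit begins exactly at $\frac{\pi}{3}$.
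\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A subset of a closed surface is said to \emph{fill} the surface when it meets every non-contractible loop. This article determines how long Brownian motion has to run before its path fills a hyperbolic surface of large genus. It also shows that the complement of the path falls apart at the moment when filling first becomes possible.

The first question is the Brownian counterpart of a problem studied by Dozier and Sapir \cite{DS}. They prove that on an expander surface of genus $g$ with systole bounded below, most closed geodesics of length much larger than $g(\log g)^2$ fill. The second question is the counterpart for surfaces of the fragmentation problem of Benjamini and Sznitman \cite{BSz}. As far as we know, a threshold had not been established for either of the two Brownian questions.

Let $X$ be a closed, connected, orientable hyperbolic surface of genus $g$ and area $V=4\pi(g-1)$. Under $P$, let $(\omega_t)_{t\ge0}$ be the Brownian motion on $X$ with generator $\Delta$ and uniformly distributed starting point. The \emph{filling time} is
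\begin{equation}\label{0.1}
T=\inf\{t\ge0;\ \omega[0,t]\mbox{ fills }X\}.
\end{equation}
We do not thicken the path, so its complement has full area at all times. A loop which avoids $\omega[0,t]$ is also avoided for a slightly longer time, and therefore $\omega[0,t]$ fills exactly when $T\le t$.

We work with sequences of surfaces for which $V\to\infty$, the spectral gap and the systole stay bounded away from zero, and short geodesics are not too numerous and are far apart, see (H1)--(H3) in Section 1. Theorem \ref{thm1} states that for $u<\frac\pi3$, with probability tending to one,
\begin{equation}\label{0.2}
\begin{array}{l}
\mbox{$X\setminus\omega[0,uV]$ has a component of area at least $c(u)V$}\\
\mbox{which contains a non-contractible loop.}
\end{array}
\end{equation}
Theorem \ref{thm2} states that for $u>\frac\pi3$ all components have area $o(V)$, and that
\begin{equation}\label{0.3}
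P[T\le uV]=\prod_{\gamma}\big(1-p_u(|\gamma|)\big)+o(1).
\end{equation}
The product runs over the simple closed geodesics of $X$, and $|\gamma|$ is the length of $\gamma$. The number $p_u(t)$ is the probability that a Poisson cloud of Brownian excursions of intensity $u$, in the hyperbolic cylinder with core length $t$, leaves some non-contractible loop untouched. If the systole diverges the product tends to one, so that $T/g\to\frac{4\pi^2}{3}$ in probability.

For a Weil--Petersson random surface of genus $g\to\infty$ we find in Theorem \ref{thm3} that
\begin{equation}\label{0.4}
\lim_g P[T\le uV]=
\begin{cases}
0,&u<\frac\pi3,\\[1ex]
\exp\Big\{-\displaystyle\int_0^\infty p_u(t)\,\frac{\cosh t-1}{t}\,dt\Big\}>0,&u>\frac\pi3.
\end{cases}
\end{equation}

The value $\frac\pi3$ comes from conformal invariance. Near a typical point, $\omega[0,uV]$ looks like a Poisson cloud of Brownian excursions in the Poincar\'e disc. Drewitz, Elias, Pr\'evost, Tykesson and Viklund \cite{DEPTV} proved that the vacant set of this cloud percolates exactly when $u<\frac\pi3$. Local convergence alone yields neither (\ref{0.2}) nor (\ref{0.3}), and the passage from the disc to the surface is the subject of this work.

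Above the threshold one has to exclude \emph{all} long vacant loops, including those which are much longer than the injectivity radius. We show that a geodesic segment of length $L$ which keeps away from itself on $X$ is accompanied by a vacant path with probability at most $ce^{-sL}$, where $s>1$. A minimal segment which does come close to itself determines a simple closed geodesic, and the number of these grows at exponential rate at most one. A union bound then confines every long vacant path to the vicinity of one short geodesic.

Below the threshold we merge large vacant components by sprinkling. In two dimensions a strand of the path cannot be moved out of the way by a local modification. One has to erase long pieces of the path and join up what remains, and the new junctions create new obstacles. We therefore need large components which survive the addition of any sparse set of obstacles. We obtain them from the fact that a hyperbolic polygon with $n$ vertices has area less than $\pi n$.

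The article is arranged as follows. Section 1 introduces the excursion cloud, states Theorems \ref{thm1} and \ref{thm2}, and lists the steps of their proof. Section 2 establishes two properties of the cloud. Section 3 compares Brownian motion on $X$ with the cloud. Section 4 treats geodesic segments, and Section 5 completes the proof of Theorem \ref{thm2}. Section 6 proves Theorem \ref{thm1}. Section 7 contains the application to random surfaces and some open questions.

The letter $c$ stands for a positive constant which may change from line to line. It may depend on the bounds in (H1), (H2) and on the levels $u$ under consideration. Any further dependence is displayed, as in $c(k)$. The abbreviation w.h.p.\ means with probability tending to one as $V\to\infty$.

We end with some references. Random interlacements, of which the excursion cloud is a continuous version, were introduced in \cite{Sz10}. Comparing a trace with interlacements by way of independent pieces and Poissonization is a technique of \cite{Sz09} and \cite{TW}. The sharpness of the transition on the discrete torus is the object of \cite{DGRST}. The work closest to Theorem \ref{thm1} is that of \v{C}ern\'y, Teixeira and Windisch \cite{CTW} on locally tree-like regular expander graphs. We use their construction of the path from segments and bridges, together with the sprinkling argument for expanders of \cite{ABS}. The excursion measure and its intersection exponents go back to \cite{LW}. The linear bound on the volume of hyperbolic convex hulls is studied in all dimensions in \cite{BE}.

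\section{Notation and statement of the results}

This section recalls the excursion cloud and the facts about it that we quote from the literature. We then formulate our assumptions on the surfaces and state the two main theorems.

We write $\IH$ for the hyperbolic plane, $d$ for the distance and $B(x,r)$ for balls. The area of $K$ is $|K|$, and its closed $r$-neighborhood is $K^{(r)}$. An oriented geodesic of $\IH$ with a base point defines coordinates $(\xi,\zeta)$: here $\xi$ is the position of the orthogonal projection on the geodesic, and $\zeta$ is the signed distance to the geodesic. The quotient of $\IH$ by $\xi\mapsto\xi+t$ is the hyperbolic cylinder $C_t$.

Let $Y$ be $\IH$ or $C_t$. It is conformally a disc or an annulus, and so carries the conformally invariant Brownian excursion measure $\nu$, see \cite{LW} and Chapter 5 of \cite{La}. We normalize it so that in the upper half-plane $\nu=\int_\IR dx\,\lim_{\ve\to0}\ve^{-1}P_{x+i\ve}$. The two endpoints then have intensity $dx\,dy/(\pi(x-y)^2)$. We run the excursions at the speed of hyperbolic Brownian motion with generator $\Delta$. They become trajectories $(w_t)_{t\in\IR}$ modulo time shift. The occupation measure of $\nu$ is the hyperbolic area, and the Markov property and reversibility give
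\begin{equation}\label{palm}
\int\nu(dw)\int_\IR F(w_{t+\cdot})\,dt=\int_Y E_y[F]\,dy ,\qquad F\ge0,
\end{equation}
where on the right the past and the future are independent Brownian motions from $y$. By (\ref{palm}), the measure $\nu$ of $\IH$ is obtained from that of $C_t$ by summing over all lifts.

The trajectories which meet a given compact subset of $Y$ have finite mass. So do the trajectories whose closure meets two given disjoint closed subsets of the closed disc. Hyperbolic Brownian motion escapes at unit speed and converges to a boundary point with atomless law. Hence for $\nu$-a.e.\ trajectory in $\IH$,
\begin{equation}\label{speed}
\mbox{$\xi(w_t)$ is bounded, and $|\zeta(w_t)|/|t|\to1$ as $t\to\pm\infty$.}
\end{equation}
Each of the two \emph{ends} of $w$ is thus \emph{positive} or \emph{negative}, according to the sign of $\zeta$. A \emph{barrier} is a pair of trajectories, possibly equal, which have a common point, the first having a positive end and the second a negative end.

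The \emph{cloud at level $u$} is the Poisson process of intensity $u\nu$. We denote its law by $\IP$ and the union of its trajectories by $\cI^u$. Points outside $\cI^u$ are called \emph{vacant}. By the Harris--FKG inequality, decreasing events are positively correlated. We set
\begin{equation}\label{p}
p_u(t)=\IP[\,C_t\setminus\cI^u\mbox{ contains a non-contractible loop}\,].
\end{equation}

We need the following facts on the cloud in the upper half-plane. Consider the union of $[0,\infty)$ and of the trajectories with both ends in $(0,\infty)$. After filling in, this set is a one-sided restriction sample of exponent $u/\pi$. Its boundary seen from $(-\infty,0)$ is an SLE$_{8/3}(\rho)$ curve $\Lambda$ from $0$ to $\infty$ with force point $0^+$, where $\rho>-2$ solves $(3\rho+10)(\rho+2)/32=u/\pi$. See \cite{LSW}, \cite{We}, and \cite{DEPTV} for the present normalization. The curve $\Lambda$ is simple and tends to infinity, see \cite{MS}. Put $\eta=(\rho+2)(3\rho+8)/8$. This is an increasing function of $u$, and at $u=\frac\pi3$ one has $\rho=-\frac23$ and $\eta=1$. By Theorems 1.8 and 1.6 of \cite{MW},
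\begin{align}
&\IP[\Lambda\mbox{ comes within Euclidean distance $\ve$ of }1]=\ve^{\eta+o(1)},\mbox{ as $\ve\to0$},\label{sle1}\\
&\mbox{if $\eta<1$, then a.s.\ $\Lambda\cap(0,\infty)$ has Hausdorff dimension $1-\eta$.}\label{sle2}
\end{align}

We turn to the surfaces. We consider a sequence $X=\Gamma\backslash\IH$ with $V\to\infty$, and omit the index. Sums and products over $\gamma$ always run over the unoriented simple closed geodesics of $X$. Our assumptions are the following.
\begin{itemize}
\item[(H1)] The first positive eigenvalue $\lambda_1$ of $-\Delta$ and the systole are bounded away from $0$.
\item[(H2)] For each $s>1$, the sum $\sum_\gamma e^{-s|\gamma|}$ is bounded along the sequence.
\item[(H3)] For each $R$, once $V$ is large, the set $\{\varphi\in\Gamma;\ d(x,\varphi x)\le R\}$ generates a cyclic group for every $x\in\IH$.
\end{itemize}

\begin{theorem}\label{thm1} $(0<u<\frac\pi3)$

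Under {\rm(H1)} and {\rm(H2)}, w.h.p.\ the set $X\setminus\omega[0,uV]$ has a component of area at least $cV$ which contains a non-contractible loop of $X$. In particular $P[T\le uV]\to0$.
\end{theorem}

\begin{theorem}\label{thm2} $(u>\frac\pi3)$

Under {\rm(H1)--(H3)}, the largest area of a component of $X\setminus\omega[0,uV]$, divided by $V$, tends to $0$ in probability, and
\begin{equation}\label{main}
P[T\le uV]-\prod_\gamma\big(1-p_u(|\gamma|)\big)\longrightarrow0 .
\end{equation}
If in addition the systole tends to infinity, then $T/V\to\frac\pi3$ in probability.
\end{theorem}

The proofs consist of five steps.
\begin{itemize}
\item[a)] For $u>\frac\pi3$ we show that the cloud has barriers in long slabs. For $u<\frac\pi3$ we show that it has a positive density of vacant points, each surrounded by other such points of the same component.
\item[b)] We replace $\omega$ by a Poisson family of independent pieces, and compare the lifts of these pieces with the cloud.
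\item[c)] We bound the probability that a vacant path runs along a geodesic segment which keeps away from itself.
\item[d)] We reduce filling to events in the collars of the short geodesics, which gives Theorem \ref{thm2}.
\item[e)] We construct many large vacant components and merge them, which gives Theorem \ref{thm1}.
\end{itemize}

We record one consequence of (H2). Fix $b\in(0,\frac1{10}]$ smaller than one tenth of all the systoles. Let $\cN$ be a maximal $b$-separated subset of $X$, and $\wt\cN$ its preimage in $\IH$. Then $\#\cN$ is comparable to $V$, and a ball of radius $R$ in $\IH$ contains at most $ce^R$ points of $\wt\cN$.

We call $\varphi\in\Gamma$ \emph{simple} when it generates the stabilizer of a lift of a simple closed geodesic. Every non-contractible simple loop represents a simple element, and a shortest non-contractible loop based at a given point is simple, see \cite{Bu}. Let $N(R)$ be the number of $\Gamma$-orbits of pairs $(v,\varphi)$ with $v\in\wt\cN$, $\varphi$ simple and $d(v,\varphi v)\le R$.

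\begin{lemma}\label{count}
Under {\rm(H1)} and {\rm(H2)}, one has $N(R)\le c(s)e^{sR}$ for all $s>1$ and $R\ge0$.
\end{lemma}

\begin{proof}
Let $\varphi$ have translation length $t\le R$. In the coordinates of its axis,
\begin{equation}\label{disp}
\sinh\big(d(x,\varphi x)/2\big)=\cosh\zeta(x)\,\sinh(t/2).
\end{equation}
The part of $C_t$ where the displacement is at most $R+1$ therefore has area at most $2t\sinh(\frac{R+1}2)/\sinh(\frac t2)\le c(1+R)e^{(R-t)/2}$. It contains the disjoint discs of radius $b/2$ around the points to be counted. Consequently $N(R)\le c(1+R)\sum_{|\gamma|\le R}e^{s'(R-|\gamma|)}$ for $1<s'<s$, and (H2) applies.
\end{proof}

We call $v\in\cN$ \emph{thick} when the injectivity radius at $v$ is at least $\frac14\log V$. By the lemma, with $s=\frac32$, at most $cV^{3/4}$ points of $\cN$ fail to be thick.

\section{Two properties of the excursion cloud}

This section contains step a). It takes place entirely in $\IH$, where we fix an origin $o$. Let $\cB_r$ be the event that the cloud contains a barrier whose trajectories lie in the slab $\{0<\xi<r\}$. On $\cB_r$ no vacant path joins $\{\xi\le0\}$ to $\{\xi\ge r\}$.

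\begin{proposition}\label{slab} $(u>\frac\pi3)$

There is an $s>1$ such that $\IP[\cB_r^c]\le e^{-sr}$ for all large $r$. Moreover
\begin{align}
&p_u(t)\le ce^{-st},\mbox{ for $t>0$},\label{pdecay}\\
&\lim_{L\to\infty}\IP[\mbox{a vacant path joins $B(o,1)$ to $\partial B(o,L)$}]=0.\label{arm}
\end{align}
\end{proposition}

\begin{proof}
We work in the upper half-plane, with the imaginary axis as reference geodesic. With $\ve=e^{2-r}<\frac12$, we place the slab at $\{\ve/e<|z|<e\}$ and write $A=\{\ve\le|z|\le1\}$. Let $F$ be the event that every trajectory which meets $A$ lies in the slab, and that no trajectory with an end in $[-\frac12,0]$ meets the unit circle. By scale invariance the forbidden trajectories have mass at most $c$. Both $F$ and $\cB_r^c$ are decreasing, so $\IP[\cB_r^c]\le c\,\IP[\cB_r^c\cap F]$. On $\cB_r^c\cap F$, no barrier has a common point in $A$.

Consider the trajectories with both ends in $(-\frac12,\infty)$, endpoints included. Let $K_-$ be the union of $[-\frac12,0]$ and of those which have an end in $(-\frac12,0)$. Let $K_+$ be the union of $[0,\infty)$ and of the others. Both sets are closed, since only finitely many trajectories exceed any given spherical diameter.

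On $\cB_r^c\cap F$ the set $K_-$ lies in the unit disc, and $K_-\cap K_+\subseteq\{|z|\le\ve\}$. Indeed, a non-real common point with $|z|>\ve$ would be the common point of a barrier in $A$. A real one would be the end of a trajectory which passes through $A$ and is a barrier by itself.

The curve $\Lambda$ attached to the half-line $(-\frac12,\infty)$ lies in $K_-\cup K_+$. It starts in $K_-$ and is unbounded. Being connected, it meets $K_-\cap K_+$, and so comes within distance $\ve$ of $0$. By (\ref{sle1}) we obtain $\IP[\cB_r^c]\le e^{-(\eta+o(1))r}$, and $\eta>1$. This is the first claim.

The slab $\{0<\xi<t\}$ embeds in $C_t$, and a barrier meets every non-contractible loop of $C_t$. Thus $p_u(t)\le\IP[\cB_t^c]$, which gives (\ref{pdecay}). For (\ref{arm}), cover $\partial B(o,L)$ by $ce^L$ unit balls centered on it. A path from $B(o,1)$ to one of them crosses a given slab of length $L-2$, and $e^Le^{-s(L-2)}\to0$.
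\end{proof}

For the second property we need some terminology. A \emph{marking rule of range $R_1$} decides, for a closed set $\cT\subseteq\IH$ and a point $x$, whether $x$ is \emph{marked}. It depends measurably on $\cT\cap B(x,R_1)$ only. It commutes with orientation preserving isometries, and it marks $x$ only if $B(x,\frac12)\cap\cT=\emptyset$.

Let $\wt\cN$ be any $b$-separated and $b$-dense subset of $\IH$. We say that a marked $v\in\wt\cN$ is \emph{$R_0$-supported} if $B(v,\frac12)$ lies in the convex hull of those marked points of $\wt\cN$ which are joined to $v$ by a path in $B(v,R_0)\setminus\cT$.

\begin{proposition}\label{marks} $(0<u<\frac\pi3)$

There is a $\theta>0$ with the following property. For each $\delta>0$ there are $R_0,R_1\ge1$ and a marking rule of range $R_1$ such that, with $\cT=\cI^u$, for every $\wt\cN$ as above and every $v\in\wt\cN$,
\begin{equation}\label{2.3}
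\IP[v\mbox{ is marked}]\ge\theta,\qquad\IP[v\mbox{ is marked and not $R_0$-supported}]\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
A point of the circle at infinity is \emph{accessible} from a vacant component $C$ if some path in $C$ converges to it. We call $x$ \emph{deep} if $B(x,1)$ is vacant and if, for every half-plane at distance $1$ from $x$, infinitely many points of its boundary arc are accessible from the component of $x$. Events of this kind are measurable for the completed $\sigma$-algebra.

\medskip\noindent
\emph{Deep points exist.} We use the upper half-plane. By (\ref{sle2}) there is a compact interval $I\subset(0,\infty)$ such that $\Lambda\cap I$ is infinite with positive probability. Let $O$ be a bounded neighborhood of $I$ at positive distance from $(-\infty,0]$. Independently of $\Lambda$, with positive probability no trajectory with an end in $(-\infty,0]$ meets $O$.

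Suppose that both events occur, and let $x_0$ be an accumulation point of $\Lambda\cap I$. The curve $\Lambda$ and the negative half-line bound a Jordan domain $U$, and $U\cap O$ is vacant. By the Schoenflies theorem, $U\cap O$ has a connected open subset from which all points of $\partial U$ near $x_0$ are accessible. So with positive probability some vacant component has infinitely many accessible points.

Each component contains a point of a fixed countable dense set. By invariance, the component of $o$ has infinitely many accessible points with positive probability. By rotation invariance this remains true if we ask for infinitely many in a prescribed arc. We apply the Harris--FKG inequality to finitely many short arcs covering the circle, and to the event that $B(o,1)$ is vacant. This yields $\IP[o\mbox{ is deep}]>0$. We call this probability $2\theta$.

\medskip\noindent
\emph{Deep points surround each other.} For a component $C$ containing deep points, let $K(C)$ be the closed convex hull of these points. We claim that a.s.
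\begin{equation}\label{hull}
B(x,1)\subseteq K(C),\mbox{ for every such $C$ and every deep $x\in C$.}
\end{equation}
Let $O(C)$ be the union of the open ideal triangles whose vertices are accessible from $C$. These sets are disjoint for different components. Indeed, two overlapping ideal triangles either have crossing sides or coincide, and in both cases planarity forces the two components to meet.

Move each point of $O(C)$ to the nearest point of $K(C)$. This transport of area is invariant in law under isometries. By the mass transport principle in $\IH$, see Section 5 of \cite{BSch}, the expected area received by a ball equals the expected area sent from it. The latter is finite.

If (\ref{hull}) fails, some open half-plane at distance less than $1$ from $x$ is disjoint from $K(C)$. It contains a half-plane $H$ which is at distance $1$ from $x$ and at positive distance from $K(C)$. Since $x$ is deep, $H\cap O(C)$ has infinite area. On the other hand, the projection of $H$ on $K(C)$ is bounded, because a segment whose endpoints have distant projections passes arbitrarily close to $K(C)$. A bounded set thus receives infinite area, which has probability zero. This proves (\ref{hull}).

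\medskip\noindent
\emph{Localization.} Provisionally, mark the points within distance $b$ of a deep point. If $v$ is marked, then $B(v,\frac12)$ is vacant. By (\ref{hull}), finitely many deep points of the component of $v$ have a convex hull containing $B(v,\frac34)$. Choose $R_0$ so that, except on an event of probability $\delta/2$, these points can be taken to be joined to $v$ by vacant paths in $B(v,R_0-1)$. By invariance $R_0$ depends neither on $v$ nor on $\wt\cN$.

Replace each of these deep points by a point of $\wt\cN$ within distance $b$. The new points are marked and are joined to $v$ in $B(v,R_0)$. Since neighborhoods of convex sets are convex, their convex hull contains $B(v,\frac34-b)$. So (\ref{2.3}) holds for the provisional marking, with $2\theta$ and $\delta/2$.

Finally, take a rotation invariant version of the conditional probability that $o$ is provisionally marked, given $\cI^u\cap B(o,R_1)$. Mark $o$ when this probability exceeds $\frac12$ and $B(o,\frac12)$ is vacant, and extend the rule by isometries. By martingale convergence, the probability that the two markings differ at a given point tends to $0$ as $R_1\to\infty$. At most $ce^{R_0}$ points are involved in (\ref{2.3}), so a large $R_1$ will do.
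\end{proof}

\section{Poissonization and comparison with the cloud}

We now come to step b). From here to the end of Section 6 we assume (H1) and (H2). The main estimate is Proposition \ref{compare}. Its first bound is multiplicative, which will allow us to use it for very unlikely events.

We set
\begin{equation}\label{scales}
\ell=(\log V)^5,\qquad m=(\log V)^2 .
\end{equation}
Let $Y_1,Y_2,\dots$ be independent Brownian paths on $X$ of duration $\ell$, with uniform starting points. We call them \emph{pieces}. Given the pieces, let $Z_{ij}$, $i<j$, be independent Brownian \emph{bridges} of duration $m$ from $Y_i(\ell)$ to $Y_j(0)$.

\begin{lemma}\label{concat}
Let $k\le V$ and $i_1<\dots<i_k$ be independent of the pieces and bridges. The concatenation of $Y_{i_1},Z_{i_1i_2},Y_{i_2},\dots,Y_{i_k}$ can be coupled with $\omega$ so that w.h.p.\ it is an initial part of $\omega$. Moreover, for large $V$, the law of each $Z_{ij}$ is at most twice the law of $(\omega_t)_{t\le m}$.
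\end{lemma}

\begin{proof}
Let $\kappa_t$ be the heat kernel of $X$. The bound on the systole gives $\kappa_1(x,x)\le c$. The spectral decomposition then gives $|V\kappa_m(x,y)-1|\le cVe^{-\lambda_1(m-1)}\le V^{-2}$ for large $V$. Given the indices, the law of Brownian motion has density $\prod_{j<k}V\kappa_m(Y_{i_j}(\ell),Y_{i_{j+1}}(0))$ with respect to the law of the concatenation. This density is $1+o(1)$ uniformly. The second claim follows in the same way.
\end{proof}

The \emph{pieces at level $u$} are $Y_1,\dots,Y_n$, where $n$ is an independent Poisson variable of mean $uV/\ell$. We write $\cT^u$ for their union and $\wt\cT^u$ for its preimage in $\IH$. Let $u^\pm=u(1\pm1/\log V)$. W.h.p.\ one has $n(\ell+m)\le uV$ at level $u^-$, and $n\ell\ge uV$ at level $u^+$. Hence there are two couplings under which, respectively, w.h.p.
\begin{equation}\label{sandwich}
\cT^{u^-}\subseteq\omega[0,uV],\qquad\qquad\omega[0,uV]\subseteq\cT^{u^+}\cup\bigcup_{i<n}Z_{i,i+1}.
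\end{equation}

Brownian motion stays within distance $1$ of its starting point for a unit of time with probability at least $c$. So on any complete hyperbolic surface, for any closed set $F$,
\begin{equation}\label{hit}
P_x[\omega\mbox{ meets $F$ during }[s,t]]\le c\int_s^{t+1}P_x[\omega_r\in F^{(1)}]\,dr .
\end{equation}
In particular, a given bridge meets $F\subseteq X$ with probability at most $cm|F^{(1)}|/V$.

Let $q:Y\to X$ be a locally isometric covering, where $Y$ is a finite disjoint union of copies of $\IH$ and of cylinders. The components of $Y$ carry independent clouds. For a compact $K\subseteq Y$ we define two collections of arcs.
\begin{itemize}
\item $\cL_K$ consists of all the lifts to $Y$ of the pieces at level $u$ which meet $K$.
\item $\cA_K$ consists of one arc for each trajectory $w$ of the cloud at level $u$ which meets $K$. This arc is $w[\tau-U\ell,\tau+(1-U)\ell]$, where $\tau$ is the time of the first visit of $w$ to $K$ and $U$ is an independent uniform variable on $[0,1]$.
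\end{itemize}

\begin{proposition}\label{compare}
There is a function $\delta(W)$, depending only on the bounds in {\rm(H1)} and tending to $0$ as $W\to\infty$, with the following property. Suppose that $q$ is injective on $K^{(W)}$, where $W\ge2$, and put
\[
\ve=u\,\delta(W)\,|K^{(1)}|+c\,\ell\,|K^{(1)}|^2/V .
\]
Then for every event $E$ which is preserved by the addition of arcs,
\begin{equation}\label{mult}
P[\cL_K\notin E]\le e^{\ve}\,\IP[\cA_K\notin E].
\end{equation}
Moreover, the laws of $\cL_K$ and $\cA_K$ are at total variation distance at most $2\ve+c|K^{(1)}|/\ell$.
\end{proposition}

\begin{proof}
The lifts of a piece are indexed by the preimages of its starting point. With (\ref{palm}), the mean measure of all lifts is therefore
\begin{equation}\label{mean}
\frac u\ell\int_Y P_y[(\omega_t)_{t\le\ell}\in\cdot\,]\,dy=\frac u\ell\int\nu(dw)\int_\IR 1\{w[t,t+\ell]\in\cdot\,\}\,dt .
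\end{equation}
Let $\tau'$ be the time of the last visit to $K$. The times $t\in[\tau-\ell,\tau]$ contribute exactly the intensity of $\cA_K$. All other arcs which meet $K$ have $t\in(\tau,\tau']$. By (\ref{palm}) their mass is at most
\begin{equation}\label{rest}
\frac u\ell\int_Y P_y[\omega\mbox{ meets }K]^2\,dy\le\frac c\ell\,|K^{(1)}| .
\end{equation}
Here we used (\ref{hit}) and the fact that the Green operator has norm $4$ on $L^2(Y)$, the bottom of the spectrum being $\frac14$.

Call an element of $\cL_K$ \emph{lone} if no other lift of the same piece meets $K$. Each piece has at most one lone lift, so the lone lifts form a Poisson process. We will show that
\begin{equation}\label{lone}
\mbox{the expected number of elements of $\cL_K$ which are not lone is at most $\ve$.}
\end{equation}
This suffices. Indeed, add to the lone lifts an independent Poisson process whose intensity is the mean measure of the other elements of $\cL_K$. The added process is empty with probability at least $e^{-\ve}$. The result is the superposition of a copy of $\cA_K$ and of a Poisson process with mass bounded by (\ref{rest}). Both claims follow.

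We now prove (\ref{lone}). For $y\in K^{(1)}$, let $f(y)$ be the probability that Brownian motion from $y$ leaves $K^{(W)}$ and that its projection afterwards meets $q(K)$, all before time $\ell$.

Suppose that $j\ge2$ lifts of a piece meet $K$. Since $q$ is injective on $K^{(W)}$, two lifts are never in $K^{(W)}$ at the same time. Hence, for at least $j-1\ge j/2$ of them, the event defining $f$ occurs after the first visit to $K$. The expectation in (\ref{lone}) is thus at most $2\int f\,d\mu$, where $\mu$ is the mean measure of the points where the lifts first meet $K$.

By the strong Markov property, for $x\in K$ the value $f(x)$ is at most the average of $f$ over $B(x,b)$. By (\ref{hit}) and (\ref{mean}), $\mu(B(y,b))\le cu$ for all $y$. Therefore $\int f\,d\mu\le cu\int_{K^{(1)}}f(y)\,dy$.

Let $\delta_0(W)$ be the probability that Brownian motion in $\IH$ reaches distance $W-1$ before time $\sqrt W$. It tends to $0$ as $W\to\infty$. Let $\chi$ be the indicator of $q(K^{(1)})$. By (\ref{hit}) and the spectral gap of $X$,
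\begin{align*}
\int_{K^{(1)}}f(y)\,dy&\le\delta_0(W)|K^{(1)}|+c\int_{\{\sqrt W\le t\le\ell+1\}}\langle\chi,e^{t\Delta}\chi\rangle\,dt\\
&\le\Big(\delta_0(W)+\frac c{\lambda_1}e^{-\lambda_1\sqrt W}\Big)|K^{(1)}|+c\,\ell\,|K^{(1)}|^2/V .
\end{align*}
This proves (\ref{lone}).
\end{proof}

\begin{remark}\label{local}\rm
Fix $R$, and consider pieces at a level which tends to $u$. Let $K$ be the closed ball of radius $R$ around a lift of a thick point. We can take $W=\frac14\log V-R-1$. W.h.p.\ the arcs of $\cA_K$ contain all the visits of their trajectories to $K$. Hence the trace in $K$ of the lifted pieces is within total variation distance $o(1)$ of $\cI^u\cap K$, uniformly in the thick point.

Taking for $Y$ two copies of $\IH$, we see that the traces around two thick points at distance at least $\frac12\log V$ are asymptotically independent. All but $o(V^2)$ pairs of points of $\cN$ are of this kind. Suppose now that to each $v\in\cN$ is attached an event depending on the lifted trace within distance $R$ of $v$. By Chebyshev's inequality, the number of these events which occur differs by $o(V)$, in probability, from the sum of their probabilities for the cloud. \hfill$\square$
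\end{remark}

\section{Sparse segments}

This section is step c). We put
\begin{equation}\label{scales2}
L_1=(\log V)^{3/2},\qquad L_0=(\log V)^2,\qquad D=3L_0 .
\end{equation}
A geodesic segment $\sigma\subset\IH$ is called \emph{$W$-sparse} when $d(\sigma,\varphi\sigma)\ge W$ for all $\varphi\in\Gamma\setminus\{1\}$. Choose coordinates in which $\sigma=\{0\le\xi\le L,\ \zeta=0\}$. We say that $\sigma$ is \emph{open} when some path in $\{|\zeta|<D\}\setminus\wt\cT^{u^-}$ joins $\{\xi\le1\}$ to $\{\xi\ge L-1\}$. This notion does not depend on the orientation of $\sigma$, and is invariant under $\Gamma$.

\begin{proposition}\label{sparse} $(u>\frac\pi3)$

There are $s_1>1$ and $W$ such that, for large $V$, every $W$-sparse segment of length $L\le L_0$ is open with probability at most $ce^{-s_1L}$.
\end{proposition}

\begin{proof}
Take $1<s_1<s_2<s$, with $s$ as in Proposition \ref{slab}. Fix $r$ such that $\IP[\cB_r^c]\le\frac13e^{-s_2r}$. Then fix $h$ such that, with probability at least $1-\frac23e^{-s_2r}$, the slab $\{0<\xi<r\}$ contains a barrier with a common point in $\{|\zeta|\le h\}$.

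Let $K=\{0\le\xi\le L,\ |\zeta|\le h\}$. We may assume $L\ge r+2$. The region $\{1<\xi<L-1\}$ contains $k=[(L-2)/r]$ disjoint slabs of length $r$. We say that a collection of arcs \emph{blocks} a slab if two of its arcs, possibly equal, lie in the slab and meet, the first having an endpoint in $\{\zeta\ge D\}$ and the second an endpoint in $\{\zeta\le-D\}$. If $\cL_K$ blocks one of the slabs, then $\sigma$ is not open.

Consider the arcs of $\cA_K$ which come from trajectories contained in a given slab. These families are independent for different slabs, and are translates of each other in law. We have $u^-\to u$ and $D=o(\ell)$. So by (\ref{speed}), for large $V$, each family blocks its slab with probability at least $1-e^{-s_2r}$.

The projection is injective on $K^{(W/2-h-1)}$, and $|K^{(1)}|\le c(h)L$. We can therefore fix $W$ so large that $\ve\le(s_2-s_1)L+1$ in Proposition \ref{compare}. By (\ref{mult}), the probability that $\sigma$ is open is at most $e^{\ve}e^{-s_2rk}\le ce^{-s_1L}$.
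\end{proof}

The next lemma explains why only simple geodesics appear in (H2).

\begin{lemma}\label{minimal}
Let $W>0$, and let $\sigma=[x,y]$ satisfy $d(\sigma,\varphi\sigma)\le W$ for some $\varphi\ne1$. Suppose that no proper closed subsegment of $\sigma$, possibly reduced to a point, has this property. Then $d(y,\varphi x)\le W$ for some simple $\varphi$. If $x\ne y$, then $\sigma$ is $W$-sparse.
\end{lemma}

\begin{proof}
If $x=y$, we take a shortest non-contractible loop at this point. Let $x\ne y$. Minimality and continuity show that $\sigma$ is $W$-sparse. They also show that $d(z,\varphi z')\le W$, with $z,z'\in\sigma$ and $\varphi\neq1$, forces $\{z,z'\}=\{x,y\}$. After possibly inverting $\varphi$, the segment $\alpha=[y,\varphi x]$ thus has length $W$. We check that $\sigma\cup\alpha$ projects to a simple loop.

An interior point of $\alpha$ is at distance less than $W$ from both $\sigma$ and $\varphi\sigma$. It therefore lies on no translate of $\sigma$. If $\alpha$ met $\psi\alpha$ for some $\psi\ne1$, the triangle inequality at a common point would give $d(y,\psi y)+d(\varphi x,\psi\varphi x)\le2W$. But both terms exceed $W$ by minimality. The loop is thus simple, and it represents $\varphi\neq1$.
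\end{proof}

\section{Filling above the threshold}

In this section we perform step d) and prove Theorem \ref{thm2}. We assume (H1)--(H3) and $u>\frac\pi3$. We first treat the collars of the short geodesics, and then show that nothing else matters.

For the cloud in $C_t$, let $A_h$ be the event that $\{|\zeta|<h\}$ contains a vacant non-contractible loop. Let $A'_h$ be the event that some barrier has a common point in $\{|\zeta|\le h\}$.

\begin{lemma}\label{dich} $(R>0)$

As $h\to\infty$, one has $\IP[A_h]\to p_u(t)$ and $\IP[A'_h]\to1-p_u(t)$, uniformly in $t\le R$.
\end{lemma}

\begin{proof}
Clearly $\IP[A_h]\le p_u(t)$ and $\IP[A'_h]\le1-p_u(t)$. It is thus enough to show that $\IP[A_h\cup A'_h]\to1$ uniformly.

Call a trajectory exceptional if its two ends have the same sign and it reaches the part of $\{|\zeta|\ge h\}$ of the opposite sign. It then has an exceptional lift which meets $\{0\le\xi\le R,\ \zeta=0\}$. So the mass of the exceptional trajectories tends to $0$, uniformly in $t\le R$.

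Suppose that there is no exceptional trajectory and that $A'_h$ fails. Then no trajectory has ends of both signs. Take the union of $\{\zeta\ge h\}$ with the trajectories with positive ends, and the union of $\{\zeta\le-h\}$ with those with negative ends. These are disjoint closed sets. Choose a smooth function equal to $1$ on the first and to $-1$ on the second. A regular level set in between is compact and separates the two ends of $C_t$. It therefore contains a non-contractible loop, and $A_h$ occurs.
\end{proof}

We say that a simple closed geodesic $\gamma$ is \emph{sealed} if, in the coordinates of a lift of $\gamma$, the set $\wt\cT^{u^-}$ contains a path from $\{\zeta\ge D\}$ to $\{\zeta\le-D\}$ on which the oscillation of $\xi$ is at most $L_0/2$. Let $S_R$ be the event that all $\gamma$ with $|\gamma|\le R$ are sealed, and put $\Pi_R=\prod_{|\gamma|\le R}(1-p_u(|\gamma|))$.

\begin{proposition}\label{collar} $(R>0)$
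\[
P[S_R]\ge\Pi_R-o(1),\qquad P[T\le uV]\le\Pi_R+o(1).
\]
\end{proposition}

\begin{proof}
By (H2) the number of $\gamma$ with $|\gamma|\le R$ is bounded. Let $Y$ be the disjoint union of the corresponding cylinder covers of $X$, and let $K$ be the union of their subsets $\{|\zeta|\le h\}$. By (H3), the distance between distinct lifts of these geodesics tends to infinity. So $q$ is injective on $K^{(W)}$ for some $W\to\infty$. By Proposition \ref{compare}, for fixed $h$, the collection $\cL_K$ at level $u^\pm$ is within total variation distance $o(1)$ of $\cA_K$ at level $u$.

Each trajectory which meets $K$ has a lift to $\IH$ that enters $\{|\zeta|\le h\}$ at a point with $0\le\xi\le R$. We apply (\ref{speed}) to these lifts. It shows that w.h.p.\ every arc of $\cA_K$ has its two endpoints in $\{|\zeta|\ge D\}$, with the signs of the corresponding ends, and has $\xi$-oscillation at most $L_0/4$. When this holds, $A'_h$ in the cylinder of $\gamma$ implies that $\gamma$ is sealed. The cylinders are independent, and the first claim follows from Lemma \ref{dich} by letting $h\to\infty$.

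For the second claim we use the second coupling in (\ref{sandwich}). The bridges meet $q(K)$ with probability at most $c(h,R)\,m/\ell\to0$. If they do not, and if $A_h$ occurs in one of the cylinders, then $\omega[0,uV]$ misses a non-contractible loop of $X$. We conclude again with Lemma \ref{dich}.
\end{proof}

\begin{proposition}\label{long}
For each $\delta>0$ there is an $R$ such that
\[
\limsup P[S_R\mbox{ occurs and $\cT^{u^-}$ does not fill }X]\le\delta .
\]
\end{proposition}

\begin{proof}
Let $s_1$ and $W$ be as in Proposition \ref{sparse}, and put $W'=W+2$. Let $J,J'\ge10$ be constants to be chosen, and define the closed set
\[
\Theta=\{x\in\IH;\ d(x,\varphi x)\le J+W'\mbox{ for some simple }\varphi\}.
\]
A \emph{test segment} is a $W$-sparse segment $[v,v']$ with $v,v'\in\wt\cN$, of length $L\le L_1+2$, which is of one of the following kinds:
\begin{itemize}
\item[i)] $L\ge L_1-2$;
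\item[ii)] $L\ge J-2$, and $d(v',\varphi v)\le W'+2$ for some simple $\varphi$;
\item[iii)] $|L-J'|\le2$, and $d(v,\Theta)\le2$.
\end{itemize}
We count them modulo $\Gamma$. There are at most $cVe^{L_1}$ of the first kind. There are at most $cN(j+W'+3)$ of the second kind with $L\in[j,j+1]$. There are at most $cN(J+W'+4)e^{J'}$ of the third kind. Fix $s_0\in(1,s_1)$. By Lemma \ref{count} and Proposition \ref{sparse}, the probability that some test segment is open is at most
\begin{equation}\label{union}
cVe^{-(s_1-1)L_1}+ce^{-(s_1-s_0)J}+c(J)e^{-(s_1-1)J'} .
\end{equation}
The first term tends to $0$. We choose $J$, and then $J'$, so that the other two add up to at most $\delta$. We set $R=J+W'+2J'+2$.

Suppose that no test segment is open and that $\cT^{u^-}$ does not fill. We show that $S_R$ fails when $V$ is large. A non-contractible loop avoiding $\cT^{u^-}$ lifts to an unbounded path. Hence there is a path $\beta$ avoiding $\wt\cT^{u^-}$, which goes from some $x$ to some $y$ with $d(x,y)=L_0$, and stays within distance $L_0$ of $x$. Let $\sigma=[x,y]$.

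Take a subsegment of $\sigma$ of length at least $10$, and move its endpoints by at most $b$ to points of $\wt\cN$. We claim that
\begin{equation}\label{approx}
\begin{array}{l}
\mbox{the new segment is open, and it is $W$-sparse}\\
\mbox{if the subsegment is $W'$-sparse.}
\end{array}
\end{equation}
The second assertion holds because the two segments are at Hausdorff distance at most $1$. For the first, let $\xi$ be the coordinate along the new segment. It is $1$-Lipschitz. It is monotone along $\sigma$, since its level sets are geodesics. The points $x$ and $y$ thus lie on the two required sides. Moreover $\beta$ stays within distance $2L_0+1<D$ of the new segment. This proves (\ref{approx}).

Next, every subsegment of $\sigma$ which has length at most $L_1$ and avoids $\Theta$ is $W'$-sparse. Otherwise it would contain a minimal segment $[x',y']$ as in Lemma \ref{minimal}, with $W'$ in place of $W$. We would have $d(y',\varphi x')\le W'$ for some simple $\varphi$. Since $x'\notin\Theta$, this would force $d(x',y')>J$. Then (\ref{approx}) would produce an open test segment of the second kind.

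It follows that $\sigma$ meets $\Theta$, for otherwise (\ref{approx}) would produce an open test segment of the first kind. It also follows that every point of $\sigma$ is within distance $J'+1$ of $\sigma\cap\Theta$. Otherwise some subsegment of length $J'$ would avoid $\Theta$ and have an endpoint within distance $1$ of $\Theta$. This would produce an open test segment of the third kind.

Each $z\in\sigma$ thus satisfies $d(z,\varphi_zz)\le R$ for some simple $\varphi_z$. Simple elements are primitive. By (H3), applied with $R+2$, we get $\varphi_{z'}=\varphi_z^{\pm1}$ whenever $d(z,z')\le1$. So all the $\varphi_z$ have the same axis, which covers some $\gamma$ with $|\gamma|\le R$. By (\ref{disp}), $\sigma$ stays within distance $c(R)$ of this axis.

In the coordinates of the axis, $\beta$ lies in $\{|\zeta|<D\}$, and $|\xi(x)-\xi(y)|\ge L_0-c(R)$. If $\gamma$ were sealed, a translate of the sealing path by a power of $\varphi_x$ would lie strictly between $\xi(x)$ and $\xi(y)$. It would then meet $\beta$, which is impossible. So $S_R$ fails.
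\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\delta>0$. By (\ref{pdecay}) and (H2), the sum $\sum_{|\gamma|>R}p_u(|\gamma|)$ tends to $0$ as $R\to\infty$, uniformly along the sequence. We take $R$ so large that this sum is at most $\delta$ and that Proposition \ref{long} applies. By (\ref{sandwich}) and Proposition \ref{collar},
\[
\Pi_R-\delta-o(1)\le P[T\le uV]\le\Pi_R+o(1).
\]
Since $\Pi_R$ is within $\delta$ of the full product, (\ref{main}) follows. If the systole diverges the product tends to $1$, and Theorem \ref{thm1} then gives $T/V\to\frac\pi3$.

It remains to bound the areas. Given $L$, a component of $X\setminus\cT^{u^-}$ with area larger than $ce^L$ is contained in no ball of radius $L$. It is therefore covered by balls $B(v,b)$, $v\in\cN$, from which a path avoiding $\cT^{u^-}$ leads to distance $L$. By (\ref{arm}) and Remark \ref{local}, for large $L$ there are w.h.p.\ at most $\delta V$ such points $v$. We conclude with (\ref{sandwich}).
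\end{proof}

\section{The giant component below the threshold}

This section contains step e) and the proof of Theorem \ref{thm1}. We fix $u<u'<\frac\pi3$, and $p\in(0,1)$ with $(1-p)^2u'>u$. We start from the pieces $Y_1,\dots,Y_n$ at level $u'$. In each of two independent \emph{rounds}, every piece is erased with probability $p$. As in \cite{CTW}, we put in place beforehand all the bridges that may be needed to join the survivors:
\[
\cJ=\bigcup\big\{Z_{ij};\ i<j\le n,\ j-i\le(\log V)^2\big\}.
\]
W.h.p.\ the survivors have total duration at least $uV$, and consecutive survivors have indices differing by at most $(\log V)^2$. By Lemma \ref{concat} there is a coupling such that w.h.p.
\begin{equation}\label{surv}
\omega[0,uV]\mbox{ lies in the union of $\cJ$ and of the surviving pieces.}
\end{equation}
By the bound below (\ref{hit}), for each fixed $k$,
\begin{equation}\label{bridges}
E\big[\#\{v\in\cN;\ d(v,\cJ)\le k\}\big]\le c(k)\,\frac V\ell\,(\log V)^2\,m=o(V).
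\end{equation}
We first find large components before any piece is erased.

\begin{proposition}\label{classes}
There is an $a>0$ such that w.h.p.\ one can find disjoint subsets of $\cN$, called classes, with the following properties. Each class has more than $(\log V)^6$ points, and together they have at least $3aV$ points. The discs of radius $b/2$ around the points of a class lie in one component of $X\setminus(\cT^{u'}\cup\cJ)$.
\end{proposition}

\begin{proof}
Let $c_0=1+\pi/|B(o,b/2)|$. We apply Proposition \ref{marks} at level $u'$ with $\delta=\theta/(8c_0)$, and use the resulting rule for the set $\wt\cT^{u'}$. The marking is $\Gamma$-invariant. By Remark \ref{local}, w.h.p.
\begin{equation}\label{lln}
\begin{array}{l}
\mbox{at least $\frac34\theta\,\#\cN$ points of $\cN$ are marked, and}\\
\mbox{at most $2\delta\,\#\cN$ of them are not $R_0$-supported.}
\end{array}
\end{equation}

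Join two marked points of $\wt\cN$ by an edge when they are connected by a path which avoids $\wt\cT^{u'}$ and stays within distance $R_0$ of one of them. The resulting graph $\wt\cG$ has degrees at most $c(R_0)$. For a finite set $U$ of its vertices, let $U^\circ$ consist of the $R_0$-supported points of $U$ whose neighbors all lie in $U$.

The convex hull of $U$ contains the disjoint discs $B(v,b/2)$, $v\in U^\circ$. It is therefore a polygon with vertices in $U\setminus U^\circ$, and by the Gauss--Bonnet formula its area is at most $\pi\,\#(U\setminus U^\circ)$. Hence
\begin{equation}\label{iso}
\#U\le c_0\,\#(U\setminus U^\circ).
\end{equation}

From the quotient graph $\Gamma\backslash\wt\cG$, remove the vertices which are not thick or which are within distance $R_0$ of $\cJ$. Call the remaining graph $\cG$. By (\ref{bridges}), w.h.p.\ only $o(V)$ vertices are removed. The edges of $\cG$ are realized by paths which avoid $\cT^{u'}\cup\cJ$. We take as classes the components of $\cG$ with more than $(\log V)^6$ vertices. It remains to bound the number $M$ of vertices in the other components.

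We cut these components into parts of small radius. Let $\ve=(\log V)^{-1/2}$. Pick a vertex, and let $B_j$ be the graph ball of radius $j$ around it. Take the first $j$ with $\#B_{j+1}\le(1+\ve)\#B_j$. Declare $B_j$ to be a part, delete it, and repeat in what is left. Each part has radius $j\le c\,\ve^{-1}\log\log V=o(\log V)$. In total at most $c(R_0)\ve M=o(V)$ edges are cut.

The center of a part is thick. So the part and all its neighbors lie in an embedded ball of $X$, and the part lifts to a set $U$ to which (\ref{iso}) applies. A point of $U\setminus U^\circ$ is either not $R_0$-supported, or on a cut edge, or adjacent to a removed vertex. Summing over the parts, we find with (\ref{lln}) that
\[
M\le2c_0\delta\,\#\cN+o(V)=\tfrac14\theta\,\#\cN+o(V).
\]
The classes thus contain at least $\frac13\theta\,\#\cN$ points w.h.p.
\end{proof}

We say that a round \emph{clears} a ball if the ball avoids $\cJ$ and all the pieces which meet it are erased in this round.

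\begin{lemma}\label{clear} $(k\ge1,\ a>0,\ \delta>0)$

For large $V$, with probability at least $1-\delta$, the pieces and bridges have the following property. For every $A\subseteq\cN$ with $\#A\ge aV/2$, the conditional probability that a given round clears none of the balls $B(v,k)$, $v\in A$, is at most $\exp\{-c(k,a,\delta)V/\ell\}$.
\end{lemma}

\begin{proof}
Let $Q$ be the number of balls $B(v,k)$, $v\in\cN$, met by one piece. During a unit of time the piece meets at most $c(k)e^{\varrho}$ balls, where $\varrho$ is its maximal displacement. Since $\varrho$ has Gaussian tails, $E[Q^2]\le c(k)\ell^2$.

Call $v$ good if $B(v,k)$ avoids $\cJ$ and meets at most $M$ pieces, each of which has $Q\le M\ell$. By Markov's inequality and (\ref{bridges}), the expected number of points which are not good is at most $c(k)V/M+o(V)$. We choose $M$ so that, with probability at least $1-\delta$, there are at most $aV/4$ such points.

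Then $A$ contains at least $aV/4$ good points. The ball of a good point shares a piece with at most $M^2\ell$ other balls. We can thus select at least $aV/(4M^2\ell+4)$ points of $A$ whose balls meet disjoint sets of pieces. These balls are cleared independently, each with probability at least $p^M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $a$ be as in Proposition \ref{classes}. We fix $k$ so large that the following two statements hold.
\begin{itemize}
\item[1)] If $A,A'\subseteq\cN$ each have at least $aV$ points, then at least $aV/2$ points of $A$ are at distance less than $k$ from $A'$.
\item[2)] If $\wt A\subseteq\wt\cN$ has at least $aV$ points and projects injectively to $X$, then at least $aV/2$ of its points are at distance less than $k$ from $\bigcup_{\varphi\ne1}\varphi\wt A$.
\end{itemize}
If 1) fails, two sets of area at least $caV$ are at distance at least $k-1$. We apply the Poincar\'e inequality to the distance from one of them, truncated at $k-1$. This gives $\lambda_1\,caV(k-1)^2\le V$, which is false for large $k$.

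If 2) fails, at least $aV/2$ points of $\wt A$ have a $(k/3)$-neighborhood which projects injectively. In $\IH$ the perimeter of a set is at least its area, so this neighborhood has area at least $ce^{k/3}aV$. For large $k$ this exceeds $V$, which is impossible.

We now condition on pieces and bridges for which the conclusions of Proposition \ref{classes} and Lemma \ref{clear} hold. There are at most $2^{cV/(\log V)^6}$ ways to split the classes into two groups with at least $aV$ points each. For each splitting, by 1), the first round clears a ball containing a point of each group, except with probability $\exp\{-c(k,a,\delta)V/(\log V)^5\}$. So w.h.p.\ this happens for all splittings at once.

In that case some component $O$ of the complement of $\cJ$ and of the remaining pieces contains at least $aV$ points of the classes. Otherwise the components could be arranged into two groups with at least $aV$ points each, and these groups would not be connected to each other. The component $O$ has area at least $caV$.

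If $O$ contains a non-contractible loop we are done. If not, $O$ lifts homeomorphically to a set $\wt O\subset\IH$. Let $\wt A$ be the lift to $\wt O$ of the points of the classes lying in $O$. By 2) and Lemma \ref{clear}, w.h.p.\ the second round clears a ball whose lift joins $\wt O$ to $\varphi\wt O$ for some $\varphi\ne1$. The component which now contains $O$ has a loop representing $\varphi$.

By (\ref{surv}), this component lies in a component of $X\setminus\omega[0,uV]$. Since $\delta$ is arbitrary and $a$ does not depend on it, the theorem follows.
\end{proof}

\section{Weil--Petersson random surfaces}

We finally let $X$ be distributed according to the normalized Weil--Petersson volume on the moduli space of genus $g$. From now on $P$ also averages over $X$. We use four known facts, as $g\to\infty$.
\begin{itemize}
\item[(W1)] W.h.p.\ $\lambda_1$ exceeds a positive absolute constant \cite{Mi}.
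\item[(W2)] The lengths of the unoriented primitive closed geodesics converge in law to a Poisson process on $[0,\infty)$ with intensity $\frac{\cosh t-1}{t}\,dt$ \cite{MP}.
\item[(W3)] W.h.p.\ $X$ is $\frac12\log g$-tangle-free. This implies that closed geodesics shorter than $\frac15\log g$ are simple if primitive, and that the loops shorter than $\frac15\log g$ based at any point generate a cyclic group \cite{MT}.
\item[(W4)] The lengths of the simple closed geodesics have mean measure at most $c\,te^t\,dt$, uniformly in $g$.
\end{itemize}
The last fact follows from Mirzakhani's integration formula and two estimates of \cite{Mi} on Weil--Petersson volumes, namely $V_{g,n}(L_1,\dots,L_n)\le e^{(L_1+\dots+L_n)/2}V_{g,n}$ and $V_{g-1,2}+\sum_{0<i<g}V_{i,1}V_{g-i,1}\le cV_{g,0}$.

\begin{theorem}\label{thm3}
As $g\to\infty$, the limit {\rm(\ref{0.4})} holds. The variable $T/V$ converges in law to a finite random variable whose essential infimum is $\frac\pi3$. Let $M_u$ be the largest area of a component of $X\setminus\omega[0,uV]$. Then $M_u/V$ tends to $0$ in probability when $u>\frac\pi3$, and is bounded away from $0$ in probability when $u<\frac\pi3$.
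\end{theorem}

\begin{proof}
Let $\delta>0$. By (W4), for each $j\ge1$ the sum $\sum_\gamma e^{-(1+1/j)|\gamma|}$ has bounded expectation. It is thus at most some $c(j,\delta)$ outside an event of probability $\delta2^{-j}$. By (W2), the systole is at least some $c(\delta)$ outside an event of asymptotic probability $\delta$.

Together with (W1) and (W3), this gives subsets of the moduli spaces, of probability at least $1-3\delta$ for large $g$, such that every sequence of surfaces chosen from them satisfies (H1)--(H3) with the same bounds. Theorems \ref{thm1} and \ref{thm2} therefore hold uniformly on these subsets. This proves the claims on $M_u$ and the first line of (\ref{0.4}). For $u>\frac\pi3$ it gives
\[
P[T\le uV]=E\Big[\prod_\gamma\big(1-p_u(|\gamma|)\big)\Big]+o(1).
\]

By (\ref{pdecay}), $p_u$ is integrable against $te^t\,dt$. We approximate it in $L^1(te^t\,dt)$ by a continuous $f:(0,\infty)\to[0,1]$ with compact support. Replacing $p_u$ by $f$ changes the product by at most $\sum_\gamma|p_u-f|(|\gamma|)$, whose expectation is small by (W4). By (W2) and (W3), the expected product for $f$ tends to $\exp\{-\int f(t)\frac{\cosh t-1}t\,dt\}$. This proves the second line of (\ref{0.4}), where the integral is finite by (\ref{pdecay}).

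It remains to check that no mass escapes to infinity. The trajectories in $C_t$ with ends of both signs have mass $2t/\pi$. Hence $p_u(t)\le e^{-2ut/\pi}$. For $u>\frac\pi2$, the limit in (\ref{0.4}) is therefore at least $(1-\frac{\pi^2}{4u^2})^{1/2}$, and this tends to $1$ as $u\to\infty$.
\end{proof}

\begin{remark}\rm ~

\medskip\noindent
1) If one only counts strands which cross a geodesic by themselves, as in the last lines of the proof, one is led to the value $\frac\pi2$. The true threshold is smaller because two strands coming from opposite sides also form a barrier when they meet.

\medskip\noindent
2) Our results do not cover the critical level $u=\frac\pi3$. In particular we have not shown that the limit law in Theorem \ref{thm3} has no atom there, and the width of the critical window is unknown to us.

\medskip\noindent
3) For $u<\frac\pi3$ we expect that the giant component is unique, and that $M_u/V$ converges to the probability that $o$ lies in an unbounded vacant component of the cloud. We have not proved this. \hfill$\square$
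\end{remark}

\begin{thebibliography}{99}

\bibitem{ABS} N.~Alon, I.~Benjamini and A.~Stacey. Percolation on finite graphs and isoperimetric inequalities. {\em Ann. Probab.} 32 (2004).

\bibitem{BE} I.~Benjamini and R.~Eldan. Convex hulls in the hyperbolic space. {\em Geom. Dedicata} 160 (2012).

\bibitem{BSch} I.~Benjamini and O.~Schramm. Percolation in the hyperbolic plane. {\em J. Amer. Math. Soc.} 14 (2001).

\bibitem{BSz} I.~Benjamini and A.-S.~Sznitman. Giant component and vacant set for random walk on a discrete torus. {\em J. Eur. Math. Soc.} 10 (2008).

\bibitem{Bu} P.~Buser. {\em Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.

\bibitem{CTW} J.~\v{C}ern\'y, A.~Teixeira and D.~Windisch. Giant vacant component left by a random walk in a random $d$-regular graph. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011).

\bibitem{DS} B.~Dozier and J.~Sapir. Counting geodesics on expander surfaces. arXiv preprint, 2023.

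\bibitem{DEPTV} A.~Drewitz, O.~Elias, A.~Pr\'evost, J.~Tykesson and F.~Viklund. Percolation for two-dimensional excursion clouds and the discrete Gaussian free field. {\em Electron. J. Probab.} 29 (2024).

\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv preprint, 2023.

\bibitem{La} G.~F.~Lawler. {\em Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.

\bibitem{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner. Conformal restriction: the chordal case. {\em J. Amer. Math. Soc.} 16 (2003).

\bibitem{LW} G.~F.~Lawler and W.~Werner. Universality for conformally invariant intersection exponents. {\em J. Eur. Math. Soc.} 2 (2000).

\bibitem{MS} J.~Miller and S.~Sheffield. Imaginary geometry I: interacting SLEs. {\em Probab. Theory Related Fields} 164 (2016).

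\bibitem{MW} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. {\em Probab. Theory Related Fields} 167 (2017).

\bibitem{Mi} M.~Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. {\em J. Differential Geom.} 94 (2013).

\bibitem{MP} M.~Mirzakhani and B.~Petri. Lengths of closed geodesics on random surfaces of large genus. {\em Comment. Math. Helv.} 94 (2019).

\bibitem{MT} L.~Monk and J.~Thomas. The tangle-free hypothesis on random hyperbolic surfaces. {\em Int. Math. Res. Not.} (2022).

\bibitem{Sz09} A.-S.~Sznitman. On the domination of random walk on a discrete cylinder by random interlacements. {\em Electron. J. Probab.} 14 (2009).

\bibitem{Sz10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. {\em Ann. of Math.} 171 (2010).

\bibitem{TW} A.~Teixeira and D.~Windisch. On the fragmentation of a torus by random walk. {\em Comm. Pure Appl. Math.} 64 (2011).

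\bibitem{We} W.~Werner. Conformal restriction and related questions. {\em Probab. Surv.} 2 (2005).

\end{thebibliography}

\end{document}
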